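\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{a4wide}

\title[Free subalgebras of domains of exponential growth]{On free subalgebras of domains of exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{quest}{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\begin{abstract}
A finitely generated algebra that contains a free algebra on two generators has exponential growth. Golod's nil algebras show that the converse is false, but they leave the question open for domains. We construct, over every field, a finitely generated connected graded domain of exponential growth with no free subalgebra on two generators. It is the algebra of a monoid that does not depend on the field, and all of its subalgebras are Ore domains.
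\end{abstract}
\maketitle

\section{Introduction}

In many classes of groups, exponential growth has a single cause. A finitely generated group of exponential growth contains a free semigroup on two generators if it is linear \cite{Ti}, soluble \cite{Ro}, or elementary amenable \cite{Ch}. The corresponding problem for rings asks when an algebra of exponential growth must contain a free algebra on two generators. Questions of this kind go back to Anick and Makar-Limanov; see \cite{Sm1, Sm2} for background.

Some hypothesis is needed, since Golod's nil algebras \cite{Go} have exponential growth. There are also algebras of exponential growth that are extensions of a locally finite ideal by a polynomial ring in one variable, such as the one used recently by Bartholdi \cite[Section 6]{Ba}. In these examples it is zero divisors that prevent freeness, and the natural case to consider next is that of a domain. Here there is good reason to expect free subalgebras. Any domain that fails the Ore condition contains one \cite{Ja}. So does the quotient division ring of the Weyl algebra in characteristic zero \cite{ML}, and Bell and Rogalski \cite{BR1, BR2} have found free subalgebras in large classes of division rings, with their strongest results holding over uncountable fields.

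The base field matters in these problems. Smoktunowicz \cite{Sm2} showed that an algebra over a countable field may have no free subalgebra and yet acquire one when the field is extended. The recent counterexample to the Kurosh problem for division rings \cite{OA} has no free subalgebra over its centre, but it is countable, and it has no nontrivial $\N$-grading. As far as we know, there has been no example of a finitely generated domain of exponential growth without free subalgebras over an uncountable field, and no connected graded example over any field. We give one example that covers both cases.

\begin{thm}\label{thm:main}
There are a monoid $M$ with six generators and a real number $\gamma>1$ such that, for every field $K$, the monoid algebra $A=K[M]$ has the following properties:
\begin{enumerate}
\item $A=\bigoplus_{n\ge 0}A(n)$ is a connected graded domain, generated in degree one;
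\item $\dim A(n)\ge \gamma^n$ for every $n$;
\item $A$ contains no free $K$-algebra on two generators.
\end{enumerate}
Moreover, (3) holds for $A\otimes_K B$ whenever every finitely generated subalgebra of the $K$-algebra $B$ has subexponential growth.
\end{thm}

In particular, matrix rings and polynomial rings over $A$ have no free subalgebras on two generators, and by \cite{Ja} every subalgebra of $A$ is a left and right Ore domain.

One generator of $M$, called $y$, has a special role. The words that avoid $y$ represent subexponentially many elements of $M$. For each fixed $D$, so do the words in which $y$ occurs at least once in every $D$ letters. A dimension count shows that these two facts rule out free subalgebras. The exponential growth comes from words in which $y$ has positive density but is absent from longer and longer intervals. It is easy to arrange such behaviour by declaring certain words to be zero; the difficulty is to arrange it inside a torsion-free group.

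To do this we use permutational wreath products over Grigorchuk's group and the inverted orbit estimate of Bartholdi and Erschler \cite{BE1}. The device of placing generators at widely separated points of a Schreier graph is taken from their work \cite{BE2}; see also Kassabov and Pak \cite{KP}. They also obtained exponential growth from inverted orbits of linear size \cite{BE3}. The additional ingredient here is a family of finite permutation actions, given in Proposition \ref{prop:key}, in which inverted orbits grow quickly along one periodic word and slowly once that word is interrupted.

The paper is arranged as follows. Section 2 collects the facts we need about growth, inverted orbits, and zero divisors. Section 3 constructs the finite actions. In Section 4 we define $M$ and prove Theorem \ref{thm:main}, and Section 5 contains some questions.

\section{Growth and inverted orbits}

We write $\N=\{0,1,2,\ldots\}$. Groups act on the right. Words are always positive, that is, they involve no inverses of letters, and $|w|$ is the length of a word $w$. A \emph{subword} consists of consecutive letters.

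An algebra generated by a finite-dimensional subspace $V$ containing $1$ has \emph{exponential growth} if $\lim_n(\dim V^n)^{1/n}>1$, and \emph{subexponential growth} otherwise. The same terms are used for finitely generated groups, with the size of the ball of radius $n$ in place of $\dim V^n$.

\begin{defn}
Suppose that each letter of an alphabet acts as a permutation of a set $X$, and let $w=s_1\cdots s_n$ be a word. A point $x$ \emph{visits} a point $p$ under $w$ if $xs_1\cdots s_t=p$ for some $t$ with $0\le t\le n$. The \emph{inverted orbit} $O_p(w)$ is the set of points that visit $p$ under $w$.
\end{defn}

For a nonzero integer $i$, let $\nu(i)$ be the exponent of $2$ in $i$. Give the edge $\{i-1,i\}$ the labels
\begin{equation}\label{eq:labels}
\begin{cases}
a & \text{if } \nu(i)=0,\\
b,c & \text{if } \nu(i)\equiv 1 \pmod 3,\\
b,d & \text{if } \nu(i)\equiv 2 \pmod 3,\\
c,d & \text{if } \nu(i)\equiv 0 \pmod 3 \text{ and } \nu(i)>0.
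\end{cases}
\end{equation}
Using the edges with $i\ge1$, we let each of $a,b,c,d$ act on $\N$ by interchanging the ends of every edge that it labels and fixing all other points. Thus a letter moves a point by at most one.

\begin{thm}\label{thm:H}
There is a left-orderable group $H$ of subexponential growth, generated by elements $a,b,c,d$, which acts on $\N$ in the way just described. There are constants $C_0$ and $0<\alpha<1$ such that $|O_0(w)|\le C_0n^{\alpha}$ for every $n\ge1$ and every word $w$ in $a,b,c,d$ of length at most $n$.
\end{thm}

This is a combination of known results. The group $H$ is Grigorchuk's torsion-free group of intermediate growth \cite{Gr}, whose orderability was shown by Grigorchuk and Mach\`i \cite{GM}; see also \cite{Na}. It acts faithfully on infinite sequences of integers, preserving the lexicographic order. The element $a$ adds $1$ to the first entry. The elements $b,c,d$ fix the first entry, and act on the rest of the sequence as $a,a,1$ respectively if that entry is even, and as $c,d,b$ respectively if it is odd. Reduction modulo $2$ maps $H$ onto the first Grigorchuk group. When the orbit of the binary sequence $111\cdots$ is listed in Gray code order, the action on it is given by (\ref{eq:labels}); see \cite{BG}. The bound on inverted orbits is proved in \cite[Section 4]{BE1}, with $\alpha\approx0.7674$.

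We shall also use the \emph{two-sided line}. This is the set $\Z$, with the labels (\ref{eq:labels}) for $i\ne0$ and the labels $c,d$ on the edge $\{-1,0\}$. If $P\ge 8$ is a power of $8$ and $p$ is a positive odd multiple of $P$, then for $|i|<P$ the edge $\{p+i-1,p+i\}$ of $\N$ has the same labels as the edge $\{i-1,i\}$ of the two-sided line.

\begin{lem}\label{lem:orbits}
Let $w$ be a word in $a,b,c,d$ of length at most $n$, where $n\ge1$.
\begin{enumerate}
\item For each $p\in\N$ we have $|O_p(w)|\le C_pn^{\alpha}$, where $C_p$ depends only on $p$.
\item At most $2C_0n^{\alpha}$ points of the two-sided line visit $0$ under $w$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $t$ be a word of length $p$ that carries $p$ to $0$. Its reverse $\bar t$ acts on $\N$ as the inverse of $t$. Insert $t\bar t$ at the start of $w$ and after each letter of $w$. Every point that visits $p$ under $w$ visits $0$ under the new word, whose length is at most $(4p+1)n$. This gives (1).

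The map $\Z\to\N$ that sends both $i$ and $-1-i$ to $i$, for $i\ge0$, is two-to-one and commutes with $a,b,c,d$. It sends a point that visits $0$ to a point of $O_0(w)$, which gives (2).
\end{proof}

Kropholler, Linnell, and Moody \cite{KLM} proved that the group algebra of a torsion-free soluble-by-finite group over any field is a domain. We use their theorem in the following form.

\begin{lem}\label{lem:domain}
Let $N$ be a torsion-free normal subgroup of a group $G$. If every finitely generated subgroup of $N$ is soluble-by-finite and $G/N$ is left-orderable, then $K[G]$ is a domain for every field $K$.
\end{lem}

\begin{proof}
By the theorem just quoted, $K[N]$ is a domain. Hence a product of two nonzero homogeneous elements, for the grading of $K[G]$ by $G/N$, is nonzero. Left-orderable groups have the unique product property. So a product of two nonzero elements of $K[G]$ has a homogeneous component that is a single such product.
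\end{proof}

\section{A combinatorial result}

In this section we work with words in three letters $\tau,u,v$. Such a word is \emph{separated} if neither $uv$ nor $vu$ is a subword of it.

\begin{prop}\label{prop:key}
For each integer $r\ge1$ there are a torsion-free abelian-by-finite group $\Gamma(r)$, generated by elements $\tau,u,v$, and a constant $C(r)$ with the following property. For every integer $L\ge1$ there are a finite $\Gamma(r)$-set $\Omega(r,L)$, a point $o\in\Omega(r,L)$, and subsets $Z(w)\subseteq\Omega(r,L)$, indexed by the words $w$ in $\tau,u,v$, such that:
\begin{enumerate}
\item $o(vu)^i\ne o$ whenever $0<|i|<L$;
\item $O_o(w)\subseteq Z(w)$ for every word $w$;
\item the words of length at most $n$ give at most $(n+2)^{C(r)}$ distinct sets $Z(w)$;
\item if $w$ is separated, then $|Z(w)|\le 8|w|/\sqrt r+C(r)$.
\end{enumerate}
\end{prop}

Condition (1) says that the powers of $vu$ bring a new point to $o$ once in every two letters, at least $L$ times. Conditions (2) and (4) say that in the long run a separated word brings new points to $o$ far more slowly, provided that $r$ is large. It will be important that neither $\Gamma(r)$ nor $C(r)$ depends on $L$.

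The saving in (4) comes from the following inequality. Roughly, it says that a sequence of signs cannot be strongly biased modulo many powers of $2$ at once.

\begin{lem}\label{lem:bessel}
Let $\Lambda=2^r$ and let $\epsilon:\{0,\ldots,\Lambda-1\}\to\{-1,0,1\}$. For $1\le i\le r$ and $j\in\Z/2^i\Z$, put
$$\delta_i(j)=\sum_{j+s\,\equiv\, 0\ (\mathrm{mod}\ 2^i)}\epsilon(s)\ -\sum_{j+s\,\equiv\, 2^{i-1}\ (\mathrm{mod}\ 2^i)}\epsilon(s).$$
Then $\sum_{i=1}^r\sum_{j}|\delta_i(j)|\le 2\Lambda\sqrt r$.
\end{lem}

\begin{proof}
Write $\delta_i(j)=\langle\epsilon,\psi_{i,j}\rangle$, where $\psi_{i,j}\in\mathbb R^{\Lambda}$ is the difference of the indicator functions of the two residue classes. Since $\psi_{i,j+2^{i-1}}=-\psi_{i,j}$, it suffices to bound the sum over the pairs $(i,j)$ with $0\le j<2^{i-1}$ by $\Lambda\sqrt r$.

The function $\psi_{i,j}$ is supported on the class of $-j$ modulo $2^{i-1}$ and has sum zero. Every $\psi_{i',j'}$ with $i'<i$ is constant on that class. Hence the functions $\psi_{i,j}$ with $0\le j<2^{i-1}$ are pairwise orthogonal. They satisfy $\|\psi_{i,j}\|^2=\Lambda/2^{i-1}$, and $\|\epsilon\|^2\le\Lambda$. Bessel's inequality gives $\sum 2^{i-1}\delta_i(j)^2\le\Lambda^2$, the sum being over these pairs. Over the same pairs we have $\sum 2^{1-i}=r$, and the Cauchy--Schwarz inequality finishes the proof.
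\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Put $\Lambda=2^r$ and $\rho=4r\Lambda$. For $q\in\Z$, call the interval of integers $[4q\Lambda,4(q+1)\Lambda)$ the $q$th \emph{block}. Its \emph{type} is the element of $\{1,\ldots,r\}$ congruent to $q$ modulo $r$. Let $i(h)$ be the type of the block containing $h$, and let
$$Y=\{(h,j)\ :\ h\in\Z,\ j\in\Z/2^{i(h)}\Z\}.$$
We call $h$ the \emph{height} and $j$ the \emph{lane} of the point $(h,j)$. Define a permutation $z$ of $Y$ by
$$(h,0)z=(h+1,0),\qquad (h,2^{i(h)-1})z=(h-1,2^{i(h-1)-1}),$$
with all other points fixed. Now let $\tau,u,v$ act on $\Delta=Y\times\{+,-\}$ by
$$((h,j),\pm)\tau=((h,j+1),\pm),\qquad (\xi,\pm)u=(\xi,\mp),\qquad (\xi,\pm)v=(\xi z^{\pm1},\mp).$$
The maps $u$ and $v$ are involutions. All three permutations commute with the translation $T$ that adds $\rho$ to the height. Let $\Omega(r,L)$ be the finite set of orbits of $\langle T^L\rangle$ on $\Delta$, and let $o$ be the orbit of $\tilde o=((0,0),+)$. Since $\tilde o(vu)^i=((i,0),+)$, condition (1) holds.

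Let $F$ be the free group on $\tau,u,v$, let $R$ be the kernel of its action on $\Omega(r,1)$, and put $\Gamma(r)=F/[R,R]$. An element of $R$ acts on each $\langle T\rangle$-orbit in $\Delta$ as a power of $T$. Thus $[R,R]$ acts trivially on $\Delta$, and $\Gamma(r)$ acts on every $\Omega(r,L)$. The group $R/[R,R]$ is free abelian and has finite index in $\Gamma(r)$. It is well known that $\Gamma(r)$ is torsion-free, and we recall the reason. If $x\in F\setminus R$, then $S=\langle x,R\rangle$ is free and $[R,R]\subseteq[S,S]\subseteq R$. So $x$ has nontrivial image in the free abelian group $S/[S,S]$, and no positive power of $x$ lies in $[R,R]$.

Let $\tilde Z(w)$ be the set of points of $\Delta$ that are carried to height $0$ by some prefix of $w$, and let $Z(w)$ be its image in $\Omega(r,L)$. Condition (2) is immediate. For (3), take a point whose height lies in $[0,\rho)$. As a word $w$ of length at most $n$ is applied, the heights attained by this point form an interval contained in $[-n,n+\rho]$. This interval determines which of its translates lie in $\tilde Z(w)$. There are at most $2\rho\Lambda$ such points, so there are at most $(2n+\rho+1)^{4\rho\Lambda}$ possibilities for $\tilde Z(w)$. This gives (3) for a suitable $C(r)$.

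It remains to prove (4). Let $w$ be separated, of length $n$. Appending letters $\tau$ can only enlarge $\tilde Z(w)$, so we may replace $w$ by a word
$$w_0\tau\,w_1\tau\cdots w_{N-1}\tau,\qquad \Lambda\mid N,\quad N\le n+\Lambda,$$
where each $w_s$ is a possibly empty power of $u$ or of $v$. Fix a sign, and consider only the points that start with this sign. They all have the same sign at any later time. Hence $w_s$ acts on their $Y$-coordinates as $z^{\epsilon(s)}$ for some $\epsilon(s)\in\{-1,0,1\}$. While $w_s$ is being read, a height stays within $1$ of its value at the start of $w_s$. Divide the word into $N/\Lambda$ \emph{rounds}, each made up of $\Lambda$ of the pieces $w_s\tau$. During a round, a height stays within $\Lambda$ of its value at the start of that round.

Say that a point \emph{crosses} the $q$th block in a given round if, of its heights at the start and at the end of the round, exactly one is less than $(4q+2)\Lambda$. Such a point remains in the $q$th block throughout the round. Let $i$ be the type of the block, and renumber the values of $\epsilon$ in this round from $0$ to $\Lambda-1$. Within the block, $z$ does not change lanes. So a crossing point that starts the round in lane $j$ is in lane $j+s$ when $z^{\epsilon(s)}$ is applied, and its height changes in the round by exactly $\delta_i(j)$, in the notation of Lemma \ref{lem:bessel}. At most $|\delta_i(j)|$ points starting in lane $j$ can therefore cross the block. Any $r$ consecutive blocks include each type once. By Lemma \ref{lem:bessel}, they are crossed at most $2\Lambda\sqrt r$ times in one round, and so at most $2N\sqrt r$ times altogether.

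Suppose that a point of $\tilde Z(w)$ starts at height at least $\rho$. At the start of the round in which it reaches height $0$, its height is at most $\Lambda$. It has therefore crossed each of the blocks $0,\ldots,r-1$. It follows that there are at most $2N/\sqrt r$ such points with the given sign. The blocks $-r,\ldots,-1$ give the same bound for points starting at height less than $-\rho$. At most $4\rho\Lambda$ points of $\Delta$ have height in $[-\rho,\rho)$. Adding the contributions of both signs, we obtain
$$|Z(w)|\le|\tilde Z(w)|\le 8(n+\Lambda)/\sqrt r+4\rho\Lambda.$$
This gives (4), after enlarging $C(r)$.
\end{proof}

\section{Construction}

We first define a monoid that depends on three sequences of parameters. The parameters will be chosen in the proof of Theorem \ref{thm:main}.

\begin{notn}\label{notn}
We fix the following data.
\begin{enumerate}
\item We let $8=P_1<P_2<\cdots$ be powers of $8$, and we let $r_k$ and $L_k$ be positive integers for $k\ge1$.
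\item We put $I_k=\{x\in\N: 3P_k\le x<5P_k\}$, and call $P_k,3P_k,5P_k,7P_k$ the \emph{marked points of level} $k$.
\item We put $\Gamma_k=\Gamma(r_k)$ and $\Omega_k=\Omega(r_k,L_k)$, with generators $\tau_k,u_k,v_k$ and base point $o_k$.
\item We put $\Gamma=\bigoplus_k\Gamma_k$. It acts on the set $\Omega$ of sequences $\omega\in\prod_k\Omega_k$ with $\omega_k=o_k$ for all but finitely many $k$. We write $\mathbf o=(o_1,o_2,\ldots)$.
\item We use the alphabet $\{a,b,c,d,g,y\}$. The letters $g$ and $y$ act trivially on $\N$, and $\bar w$ denotes the element of $H$ obtained from a word $w$ by deleting them.
\end{enumerate}
\end{notn}

For $x\in\N$ and a letter $s$, define $\sigma(x,s)\in\Gamma$ by
$$\sigma(P_k,g)=u_k,\qquad \sigma(7P_k,g)=v_k,\qquad \sigma(x,y)=\tau_k\quad\text{for } x\in I_k,$$
and $\sigma(x,s)=1$ in all other cases. Extend this to words by the rule $\sigma(x,ww')=\sigma(x,w)\sigma(xw,w')$. Thus a point moves along $\N$ as a word is read and \emph{collects} letters $\tau_k,u_k,v_k$ on its way, and $\sigma(x,w)$ is their product. We write $\sigma_k(x,w)$ for its component in $\Gamma_k$.

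The map $w\mapsto(\sigma(\cdot,w),\bar w)$ is a homomorphism into the wreath product $E=\Gamma^{\N}\rtimes H$. The group $E$ acts on $X=\N\times\Omega$, and a word acts by
$$(x,\omega)w=(xw,\ \omega\,\sigma(x,w)).$$
Let $\Z^{(X)}$ be the free abelian group on $X$. For $w=s_1\cdots s_n$, put
$$\lambda(w)=\sum_{t\,:\,s_t=y}\big[(0,\mathbf o)(s_1\cdots s_{t-1})^{-1}\big]\in\Z^{(X)}.$$
Then $\lambda(ww')=\lambda(w)+\lambda(w')w^{-1}$, and so
$$w\longmapsto\big(\lambda(w),\ \sigma(\cdot,w),\ \bar w,\ |w|\big)$$
is a homomorphism into the group $(\Z^{(X)}\rtimes E)\times\Z$. We let $M$ be its image, and we put $A=K[M]$. Grading $A$ by word length makes it a connected graded algebra, generated by six elements of degree one.

\begin{prop}\label{prop:domain}
For every choice of the parameters and every field $K$, the algebra $A$ is a domain.
\end{prop}

\begin{proof}
Let $G$ be the subgroup of $\Z^{(X)}\rtimes E$ generated by the six letters, so that $M\subseteq G\times\Z$. The letters $a,b,c,d$ generate a copy of $H$ in $G$. The kernel $N$ of the projection $G\to H$ is generated by the $H$-conjugates of $g$ and $y$. It lies in $\Z^{(X)}\rtimes\Gamma^{\N}$, and hence it is torsion-free.

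Consider the subgroup $N_t$ generated by the conjugates of $g$ and $y$ by elements of $H$ of length at most $t$. Project these generators to $\Gamma_k^{\N}$. The resulting functions take values in $\{1,\tau_k,u_k,v_k\}$. The values $u_k$, $\tau_k$, and $v_k$ occur only within distance $t$ of $P_k$, $I_k$, and $7P_k$, respectively. When $P_k>t$ these three neighbourhoods are disjoint, so the image of $N_t$ in $\Gamma_k^{\N}$ is abelian. For each of the finitely many remaining $k$, the image lies in a finite direct power of $\Gamma_k$.

Thus the image of $N_t$ in $\Gamma^{\N}\subseteq\prod_k\Gamma_k^{\N}$ is abelian-by-finite, and $N_t$ is soluble-by-finite. Since $N=\bigcup_tN_t$, Lemma \ref{lem:domain} applies to the normal subgroup $N\times\Z$ of $G\times\Z$.
\end{proof}

Next we show that $M$ is large if the numbers $L_k$ are large.

\begin{prop}\label{prop:lower}
Suppose that $L_k\ge 2^k(14P_{k+1}+2)$ for all $k$. Then there is $\gamma>1$ such that $\dim A(n)\ge\gamma^n$ for all $n$.
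\end{prop}

\begin{proof}
Let $e_k$ be a word that walks the point $0$ to $7P_k$ using the letters $a,b,c,d$, applies $g$, walks it back to $P_k$, applies $g$ again, and walks it back to $0$. Taking shortest walks, we have
$$|e_k|=14P_k+2,\qquad 0\,e_k=0,\qquad \sigma(0,e_k)=v_ku_k.$$
Introduce a blank symbol $\square$, and define $U_0=\square$ and $U_k=(U_{k-1}e_k)^{L_k}$. The word $U_k$ has $n_k=L_1\cdots L_k$ blanks, where $n_0=1$, and
$$\frac{|U_k|}{n_k}=1+\sum_{j=1}^k\frac{|e_j|}{n_{j-1}}\le |e_1|+2.$$

Fill each blank of $U_k$ with $g$ or $y$, and call the resulting word $w$. Both letters fix the point $0$, and $\sigma(0,g)=\sigma(0,y)=1$. Number the blanks $0,\ldots,n_k-1$. Blank number $t$ is preceded by $\lfloor t/n_{j-1}\rfloor$ copies of $e_j$, for $1\le j\le k$. If it is filled with $y$, then it contributes to $\lambda(w)$ the point $(0,\omega^{(t)})$, where
$$\omega^{(t)}_j=o_j(v_ju_j)^{-\lfloor t/n_{j-1}\rfloor}\quad(j\le k),\qquad \omega^{(t)}_j=o_j\quad(j>k).$$
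This point does not depend on how the other blanks are filled.

Suppose that $t\ne t'$, and take the largest $j\le k$ with $\lfloor t/n_{j-1}\rfloor\ne\lfloor t'/n_{j-1}\rfloor$. Then $\lfloor t/n_j\rfloor=\lfloor t'/n_j\rfloor$, so the two exponents differ by less than $L_j$. Proposition \ref{prop:key}(1) gives $\omega^{(t)}\neq\omega^{(t')}$. Hence $\lambda(w)$ determines the filling, and $\dim A(|U_k|)\ge 2^{n_k}$.

The sequence $\dim A(n)$ is submultiplicative, so $(\dim A(n))^{1/n}$ converges to its infimum. We may therefore take $\gamma=2^{1/(|e_1|+2)}$.
\end{proof}

We turn to upper bounds. In the next two lemmas, $k$ is fixed and $m\ge2$. A \emph{constant of level} $k$ is a number that depends only on
$$k,\qquad P_1,\ldots,P_k,\qquad r_1,\ldots,r_k,\qquad L_1,\ldots,L_{k-1}.$$
The constants implied by the $O$-notation in both proofs are of this kind.

\begin{lem}\label{lem:sigma}
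There is a constant $C$ of level $k$ such that, if $P_{k+1}>2m+1$, then the words $w$ of length at most $m$ give at most $\exp(Cm^{\alpha}\log m)$ distinct functions $\sigma(\cdot,w)$.
\end{lem}

\begin{proof}
We may fix the number $\ell\le m$ of occurrences of $y$ in $w$. A point $x$ that visits no marked point of level $j$ never enters or leaves $I_j$, and collects no $u_j$ or $v_j$. For such a point, $\sigma_j(x,w)$ is $\tau_j^{\ell}$ if $x\in I_j$, and is $1$ otherwise.

First let $j\le k$. By Lemma \ref{lem:orbits}(1), only $O(m^{\alpha})$ points visit a marked point of level $j$, and they all lie in $[0,7P_j+m]$. For each of them, $\sigma_j(x,w)$ lies in the ball of radius $m$ in $\Gamma_j$, whose size is bounded by a polynomial in $m$. So there are at most $\exp(O(m^{\alpha}\log m))$ possibilities for $\sigma_1,\ldots,\sigma_k$.

All the higher levels are treated together. Let $w$ act on the two-sided line, and follow the point that starts at $i$, where $|i|\le m$. Let $\mu(i)$ be the number of letters $g$ read while this point is at $0$. Let $\kappa(i)$ be the number of letters $y$ read while it is at a nonnegative integer. If $j>k$, then $P_j>2m+1$. So if $p$ is a marked point of level $j$, the trajectory of $p+i$ in $\N$ is the translate by $p$ of the trajectory of $i$. Therefore
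\begin{align*}
\sigma_j(P_j+i,w)&=u_j^{\mu(i)}, & \sigma_j(3P_j+i,w)&=\tau_j^{\kappa(i)},\\
\sigma_j(7P_j+i,w)&=v_j^{\mu(i)}, & \sigma_j(5P_j+i,w)&=\tau_j^{\ell-\kappa(i)}.
\end{align*}
No other point visits a marked point of level $j$. Thus $\ell$, $\mu$, and $\kappa$ determine $\sigma_j$ for every $j>k$.

If $i$ does not visit $0$, then $\mu(i)=0$, and $\kappa(i)$ is $\ell$ or $0$ according to the sign of $i$. By Lemma \ref{lem:orbits}(2), at most $2C_0m^{\alpha}$ points visit $0$. Hence there are at most $\exp(O(m^{\alpha}\log m))$ pairs $(\mu,\kappa)$, and the result follows.
\end{proof}

We say that a word is $D$-\emph{dense} if each of its subwords of length $D$ contains $y$.

\begin{lem}\label{lem:lambda}
Put $Q=\prod_{j<k}|\Omega_j|$, and suppose that $\sqrt{r_k}\ge16kP_kQ$. There is a constant $C$ of level $k$ such that, if $P_{k+1}>m$, then the $2P_k$-dense words $w$ of length at most $m$ give at most
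$$\exp(Cm^{\alpha}\log m)\binom{m+s}{s},\qquad s=\lfloor m/k+Cm^{\alpha}\rfloor,$$
distinct elements $\lambda(w)$.
\end{lem}

\begin{proof}
For $x\in\N$, let $w_x$ be the word formed by the letters $\tau_k,u_k,v_k$ that $x$ collects as $w$ is read. We claim that $w_x$ is separated. Between collecting a $u_k$ and a $v_k$, in either order, the point must pass through the whole of $I_k$. So at least $2P_k$ consecutive letters of $w$ are read while it lies in $I_k$. One of these letters is $y$, and the point then collects $\tau_k$. This proves the claim.

Each letter $y$ of $w$ gives $\tau_k$ to exactly $2P_k$ points, and each letter $g$ gives a letter of level $k$ to exactly two points. Hence
\begin{equation}\label{eq:total}
\sum_{x\in\N}|w_x|\le 2P_km.
\end{equation}

Suppose that $(x,\omega)$ occurs in $\lambda(w)$. Then some prefix of $w$ carries $(x,\omega)$ to $(0,\mathbf o)$. In particular, $x\in O_0(w)$, and $\omega_k$ visits $o_k$ under $w_x$. The trajectory of $x$ stays in $[0,m]$, so $x$ collects no letter of level greater than $k$. It follows that $\lambda(w)$ is supported on
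$$S(w)=\{(x,\omega)\ :\ x\in O_0(w),\ \ \omega_k\in Z(w_x),\ \ \omega_j=o_j\text{ for }j>k\},$$
where $Z(w_x)\subseteq\Omega_k$ is the set given by Proposition \ref{prop:key}.

The set $O_0(w)$ is a subset of $[0,m]$ with at most $C_0m^{\alpha}$ elements. By Proposition \ref{prop:key}(3), each $Z(w_x)$ can be chosen in at most $(m+2)^{C(r_k)}$ ways. So there are at most $\exp(O(m^{\alpha}\log m))$ possibilities for $S(w)$. By Proposition \ref{prop:key}(4) and (\ref{eq:total}),
$$|S(w)|\le Q\left(\frac{16P_km}{\sqrt{r_k}}+C(r_k)C_0m^{\alpha}\right)\le\frac mk+O(m^{\alpha}).$$
Finally, $\lambda(w)$ is a sum of at most $m$ points of $S(w)$, with repetitions allowed. A set with at most $s$ elements gives at most $\binom{m+s}{s}$ such sums.
\end{proof}

We can now prove the theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\beta(m)$ be the size of the ball of radius $m$ in $H$. We choose the parameters recursively, together with auxiliary integers $m_k$, starting from $P_1=8$. Suppose that $P_1,\ldots,P_k$, $r_1,\ldots,r_{k-1}$, and $L_1,\ldots,L_{k-1}$ have been chosen. We make the following choices, in this order.
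\begin{enumerate}
\item[(a)] Choose $r_k$ to satisfy the hypothesis of Lemma \ref{lem:lambda}. The constants of level $k$ are now determined. Let $C$ be the larger of those in Lemmas \ref{lem:sigma} and \ref{lem:lambda}.
\item[(b)] Choose $m=m_k>k$ so large that
$$Cm^{\alpha}\le m/k\qquad\text{and}\qquad(m+1)\beta(m)\exp(2Cm^{\alpha}\log m)\le\exp(m/k).$$
This is possible because $\alpha<1$ and $H$ has subexponential growth.
\item[(c)] Choose a power $P_{k+1}$ of $8$ that exceeds both $P_k$ and $2m_k+1$.
\item[(d)] Put $L_k=2^k(14P_{k+1}+2)$.
\end{enumerate}
None of these choices involves the field. Parts (1) and (2) of the theorem follow from Propositions \ref{prop:domain} and \ref{prop:lower}.

If $s\le 2m/k$, then the binomial theorem gives
$$\binom{m+s}{s}\le k^s(1+1/k)^{m+s}\le\exp\big((2\log k+3)m/k\big).$$
Put $\eta_k=(2\log k+4)/k$, so that $\eta_k\to0$. An element of $M$ represented by $w$ is determined by $\lambda(w)$, $\sigma(\cdot,w)$, $\bar w$, and $|w|$. Moreover, $\lambda(w)=0$ if $w$ does not contain $y$. Lemmas \ref{lem:sigma} and \ref{lem:lambda} therefore give the following two statements for every $k$:
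\begin{enumerate}
\item[(i)] the words of length at most $m_k$ that do not contain $y$ represent at most $\exp(\eta_km_k)$ elements of $M$;
\item[(ii)] the $2P_k$-dense words of length at most $m_k$ represent at most $\exp(\eta_km_k)$ elements of $M$.
\end{enumerate}

Now let $B$ be a $K$-algebra whose finitely generated subalgebras have subexponential growth; the case $B=K$ will give part (3). We may assume that $B$ has an identity. Suppose that $f_1,f_2\in A\otimes_KB$ freely generate a free algebra. Write $A_{\le n}$ for the span of the words of length at most $n$, and $J_{\le n}$ for the span of those among them that contain $y$. Choose $\ell\ge1$ and a finite-dimensional subspace $V\subseteq B$ containing $1$ such that $f_1,f_2\in A_{\le\ell}\otimes V$.

Let $k$ be large, and put $n=\lfloor m_k/\ell\rfloor$ and $D=\ell n$. The $2^n$ monomials of length $n$ in $f_1,f_2$ are linearly independent and lie in $A_{\le D}\otimes V^n$. By (i), the subspace $J_{\le D}\otimes V^n$ has codimension at most $\exp(\eta_km_k)\dim V^n$ in this space. For large $k$, this number is at most $2^n-2$. Fix such a $k$. We obtain two linearly independent elements
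$$q_1,q_2\in J_{\le D}\otimes V^n,$$
each of which is a homogeneous polynomial of degree $n$ in $f_1,f_2$. Two linearly independent homogeneous elements of the same positive degree in a free algebra are themselves free. So, for every $N$, the $2^N$ monomials of length $N$ in $q_1,q_2$ are linearly independent.

A concatenation of words of length at most $D$, each containing $y$, is $2D$-dense. Take any $j$ with $P_j\ge D$, and put $N=\lfloor m_j/D\rfloor$. The monomials of length $N$ in $q_1,q_2$ then lie in $W\otimes V^{nN}$, where $W$ is spanned by the $2P_j$-dense words of length at most $m_j$. By (ii),
$$2^N\le\exp(\eta_jm_j)\dim V^{nN}.$$
As $j\to\infty$, with $n$ and $D$ fixed, we have $N\to\infty$, and the right-hand side is $\exp(o(N))$. This contradiction completes the proof.
\end{proof}

\section{Concluding remarks and questions}

The proof gives no information about free subalgebras of the quotient division ring of $A$, since it depends on the absence of $y^{-1}$. If that letter were available, a point passing through $I_k$ could collect $\tau_k$ and then $\tau_k^{-1}$, and the words $w_x$ in Lemma \ref{lem:lambda} would not need to be separated. In particular, Theorem \ref{thm:main} does not answer the following question, which belongs to the circle of problems studied in \cite{BR1, BR2}.

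\begin{quest}
Let $K$ be an uncountable field, and let $R$ be a finitely generated Ore domain of exponential growth over $K$. Must the quotient division ring of $R$ contain a free $K$-algebra on two generators?
\end{quest}

Stephenson and Zhang \cite{SZ} showed that a noetherian connected graded algebra has subexponential growth. Thus no algebra satisfying (1) and (2) of Theorem \ref{thm:main} is noetherian. Another finiteness condition is less well understood. Our construction makes new choices at infinitely many scales, and we see no way to encode them in finitely many relations.

\begin{quest}
Does every finitely presented connected graded domain of exponential growth contain a free algebra on two generators?
\end{quest}

Finally, enveloping algebras are the other standard source of graded domains. Our argument uses the fact that a single letter $y$ acts on all the points of $I_k$ at once, and we do not know a substitute for this when the generators act as derivations.

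\begin{quest}
Let $\mathfrak g$ be a finitely generated complex Lie algebra of exponential growth. Must $U(\mathfrak g)$ contain a free algebra on two generators?
\end{quest}

\end{document}
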